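\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\U}{\mathcal U}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{On extensible and uniformly finitely extensible Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Banach space $X$ is extensible if every operator from a subspace of $X$ into $X$ extends to $X$. We prove that the Lorentz sequence space $d(\omega,2)$ is extensible for suitable weights $\omega$ that tend to zero very slowly. This solves two problems arising from the work of Moreno--Plichko, Castillo--Plichko and Castillo--Ferenczi--Moreno: a) $c_0$ and $\ell_2$ are not the only separable extensible spaces, and b) a uniformly finitely extensible space need be neither an $\mathcal L_\infty$-space nor isomorphic to a Hilbert space. We obtain a continuum of mutually non-isomorphic examples, all reflexive and with a symmetric basis.
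\end{abstract}

\section{Introduction}

\subsection{Extensible and automorphic spaces}
Subspaces are closed, and operators are bounded and linear. The scalars are real, except in Corollary \ref{cons}(a).

\begin{definition}
A Banach space $X$ is \emph{extensible} if every operator $t:E\to X$, defined on a subspace $E$ of $X$, extends to an operator $T:X\to X$. It is \emph{uniformly finitely extensible} (a UFO) if there is $\lambda$ such that, whenever $E$ is finite dimensional, $T$ exists with $\|T\|\le\lambda\|t\|$.
\end{definition}

Hilbert spaces are extensible, and so is $c_0$ by Sobczyk's theorem. Lindenstrauss and Rosenthal \cite{LR} proved that $c_0$, like $\ell_2$, is even \emph{automorphic}: an isomorphism between two subspaces of infinite codimension extends to an automorphism. They conjectured that there are no other infinite dimensional separable examples.

The two extension properties above were introduced in order to study this conjecture. Moreno and Plichko \cite{MP} proved that automorphic spaces are extensible, that extensible spaces are UFO, and that $\ell_p$ and $L_p$ are not UFO for $1\le p<\infty$, $p\ne2$. Every $\mathcal L_\infty$-space is a UFO. Castillo and Plichko \cite{CP} showed that any other UFO has weak type $2$ and is near-Hilbert, that is, it has type $2-\varepsilon$ and cotype $2+\varepsilon$ for all $\varepsilon>0$. Castillo, Ferenczi and Moreno \cite{CFM} proved that a space isomorphic to its square is Hilbertian if \emph{all its subspaces} are UFO. These papers leave the following questions open.

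\begin{question}\label{q1}
Is every infinite dimensional separable extensible space isomorphic to $c_0$ or to $\ell_2$?
\end{question}

\begin{question}\label{q2}
Is every UFO either an $\mathcal L_\infty$-space or isomorphic to a Hilbert space?
\end{question}

For reflexive spaces, a positive answer would have strengthened the theorem of Lindenstrauss and Tzafriri \cite{LT71} that a space is Hilbertian if all its subspaces are complemented.

\subsection{Lorentz spaces close to $\ell_2$}
Let $(\omega_j)$ be positive and nonincreasing, with $\omega_j\to0$ and $\sum\omega_j=\infty$. The Lorentz space $d(\omega,2)$ consists of the $x\in c_0$ for which $\|x\|^2=\sum_j\omega_j(x_j^*)^2$ is finite, where $(x_j^*)$ is the nonincreasing rearrangement of $(|x_j|)$. It is reflexive, the unit vectors form a $1$-symmetric basis, and it contains a complemented copy of $\ell_2$; see \cite[Section 4.e]{LT}.

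Symmetric spaces very close to $\ell_2$ are known to imitate Hilbert space in other respects. The closest earlier examples we know are those of Casazza and Kalton \cite{CK} and of Johnson and Szankowski \cite{JS}. We answer Questions \ref{q1} and \ref{q2} in the negative.

\begin{theorem}\label{main}
There is a Lorentz space $X=d(\omega,2)$, not isomorphic to $\ell_2$, such that every operator $t$ from a subspace of $X$ into $X$ has an extension $T:X\to X$ with $\|T\|\le 2080\,\|t\|$. There is a continuum of mutually non-isomorphic such spaces.
\end{theorem}

These spaces are not automorphic (Remark \ref{notauto}), so we do not settle the conjecture of Lindenstrauss and Rosenthal. Theorem \ref{main} does show that the conjecture cannot be proved from extensibility alone. Moreover, our spaces are automorphic for subspaces that leave enough room.

\begin{theorem}\label{auto}
Let $X$ be as in Theorem \ref{main}, and let $t:E\to F$ be an isomorphism between subspaces of $X$. Suppose that each of the quotient maps $X\to X/E$ and $X\to X/F$ is an isomorphism on some copy of $X$. Then $t$ extends to an automorphism of $X$.
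\end{theorem}

\subsection{Hilbert ultrapowers}
Our method has a parallel in the work of Cuellar Carrera and Ferenczi \cite{CF} on the Kalton--Peck space $Z_2$, which builds on that of Kalton and Swanson \cite{KS}. They let operators on $Z_2$ act on a well-chosen subspace of an ultrapower of $\ell_2$, the one formed by weakly null sequences. On that subspace the twisting disappears and one is left with a $*$-algebra of Hilbert space operators. They combine this with a failure of uniform extensibility from $\ell_2$ to $Z_2$.

We use a similar device to prove that extensions exist. Our subspace of the ultrapower is generated by the sequences of vectors whose supports have bounded size. On it, the almost quadratic functions attached to an extension problem become quadratic forms, and one step of the problem is solved by an explicit formula. We then return to matrices by the functional calculus, as in Kaplansky's density theorem, and by Mazur's lemma.

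Two other ingredients are classical in spirit. Section \ref{sec3} is a Pietsch-type domination argument that uses the three-valued random variables of Rosenthal \cite{Ro}. Lemma \ref{mobius} is an instance of the linear fractional calculus for indefinite forms. Its repeated use was suggested by the one-step extension method in Pick interpolation; see \cite{AM}.

\subsection{Organization of the paper}
Section 2 defines the spaces and a scale of norms on them. In Section 3 we show that an operator on a subspace respects the whole scale, up to a Hilbertian term (Proposition \ref{dom}). Section 4 contains the ultrapower argument and the inductive step (Proposition \ref{step}). In Section 5 we iterate this step, prove Theorems \ref{main} and \ref{auto}, and derive some consequences. Section 6 lists remaining questions.

\section{Norms built from sparse vectors}

\subsection{The spaces $X_{\mathbf s}$}
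We write $|x|$ for the Euclidean norm and $\#A$ for the cardinality of $A$. A vector is \emph{$s$-sparse} if it has at most $s$ nonzero coordinates. A matrix is \emph{$s$-sparse} if all its rows and columns are. A \emph{contraction} is always a contraction for the Hilbert norm. For $x\in c_0$ and $s\in\N$, put
\[
\nu_s(x)=\max_{\#A\le s}|1_Ax|=\max\{\ip xg: g\text{ is $s$-sparse},\ |g|\le1\}.
\]

Fix $\theta=19/20$, so that $\sum_{l\ge1}\theta^l=19$ and $\theta^{-1}\le2$. Let $\mathbf s=(s_l)_{l\ge1}$ be a sequence of positive integers with
\begin{equation}\label{growth}
s_{l+1}\ge100\cdot4^l s_l^2\qquad(l\ge1).
\end{equation}
A stronger growth condition will be imposed in Section 5.

\begin{definition}
For $k\ge1$ and $x\in c_0$, let
\[
\|x\|_{[k]}^2=\sum_{l\ge k}\theta^l\nu_{s_l}(x)^2,\qquad \|x\|=\|x\|_{[1]}.
\]
We denote by $X_{\mathbf s}$ the space of those $x$ with $\|x\|<\infty$. We identify $\R^N$ with the span of its first $N$ unit vectors.
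\end{definition}

Thus $X_{\mathbf s}=d(\omega,2)$ with $\omega_j=\sum_{l:\,s_l\ge j}\theta^l$.

\begin{lemma}\label{tail}
If $k\le m$, then $\sum_{j>s_m}(x_j^*)^4\le 8\cdot4^m s_m^{-1}\|x\|_{[k]}^4$.
\end{lemma}

\begin{proof}
If $l\ge m$ and $s_l<j\le s_{l+1}$, then $j(x_j^*)^2\le\nu_{s_{l+1}}(x)^2\le2^{l+1}\|x\|_{[k]}^2$. Since $\sum_{j>s_l}j^{-2}\le s_l^{-1}$, the sum is at most $\|x\|_{[k]}^4\sum_{l\ge m}4^{l+1}s_l^{-1}$. Now use \eqref{growth}.
\end{proof}

For a Banach space $Y$, let $c_m(Y)$ be the least constant $c$ such that
\[
\sum_{i\le m}\|y_i\|^2\le c\,\Ex\Big\|\sum_{i\le m}\pm y_i\Big\|^2
\]
for all $y_1,\dots,y_m\in Y$, the signs being independent and uniform.

\begin{lemma}\label{cotype}
We have $\frac12\theta^{-k}\le c_{s_k}(X_{\mathbf s})\le\theta^{-k}$. In particular $X_{\mathbf s}$ is not isomorphic to $\ell_2$.
\end{lemma}

\begin{proof}
Take vectors $x_i$, $i\le s_k$, and let $l\ge k$. Choose for each $i$ a set attaining $\nu_{s_l}(x_i)$. The union $A$ of these sets has at most $s_l^2\le s_{l+1}$ elements. Therefore
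\[
\Ex\,\nu_{s_{l+1}}\Big(\sum\pm x_i\Big)^2\ge\sum|1_Ax_i|^2\ge\sum\nu_{s_l}(x_i)^2.
\]
Hence $\Ex\|\sum\pm x_i\|^2\ge\theta\sum\|x_i\|_{[k]}^2\ge\theta^k\sum\|x_i\|^2$, which is the upper bound. For the lower bound, note that $\|e_i\|^2=19$, while by \eqref{growth}
\[
\Big\|\sum_{i\le s_k}\pm e_i\Big\|^2=\sum_l\theta^l\min(s_l,s_k)\le21\,\theta^ks_k.\qedhere
\]
\end{proof}

\subsection{An approximate parallelogram law}
For a function $\Phi$ on a vector space, write
\[
\Delta\Phi(x,x')=\Phi(x+x')+\Phi(x-x')-2\Phi(x)-2\Phi(x').
\]

\begin{lemma}\label{para}
Let $n,r\in\N$ and $s\ge2^{r+1}n$, and put $\Phi=\frac1r\sum_{j=1}^r\nu_{2^jn}^2$. Then $\nu_n^2\le\Phi\le\nu_s^2$ and
\[
|\Delta\Phi(x,x')|\le\frac4r\big(\nu_s(x)^2+\nu_s(x')^2\big).
\]
\end{lemma}

\begin{proof}
The first assertion is clear. Apply the parallelogram law on the union of two sets attaining $\nu_m(x+x')$ and $\nu_m(x-x')$. This gives
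\[
\nu_m(x+x')^2+\nu_m(x-x')^2\le2\nu_{2m}(x)^2+2\nu_{2m}(x')^2.
\]
Averaging over $m=2^jn$, we get $\Delta\Phi(x,x')\le\frac2r(\nu_s(x)^2+\nu_s(x')^2)$. Apply this last inequality to the pair $(x+x',x-x')$. Since $\Delta\Phi(x+x',x-x')=-2\Delta\Phi(x,x')$ and $\nu_s$ is a norm, the lower bound follows.
\end{proof}

\section{A domination theorem}\label{sec3}

An operator that is bounded for $\|\cdot\|$ need not be bounded uniformly for the norms $\|\cdot\|_{[k]}$. We show that a single Hilbertian seminorm accounts for the failure.

We use the following form of Ky Fan's lemma \cite[9.10]{DJT}. Let $\mathcal F$ be a convex family of continuous affine functions on a compact convex set. If each member of $\mathcal F$ is nonnegative at some point, then there is a point at which all of them are nonnegative.

\begin{proposition}\label{dom}
Let $E$ be a subspace of $\R^N\subseteq X_{\mathbf s}$, and let $t:E\to\R^N$ satisfy $\|t\|\le1$. There is a positive semidefinite quadratic form $\phi$ on $\R^N$ with $\phi(x)\le\|x\|^2$ for all $x$, and
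\[
\|tz\|_{[k]}^2\le168\big(\|z\|_{[k]}^2+\phi(z)\big)\qquad(z\in E,\ k\ge1).
\]
\end{proposition}

\begin{proof}
Consider the forms $\phi(x)=\sum\phi_jx_j^2$ with $\phi_j\ge0$ and $\phi\le\|\cdot\|^2$. They make up a compact convex set. For each $\sigma\in\R^N$, one of them satisfies $\phi(\sigma)=\|\sigma\|^2$: take $(\phi_j)=\sum_l\theta^l1_{A_l}$, where $A_l$ attains $\nu_{s_l}(\sigma)$. By Ky Fan's lemma it is therefore enough to prove
\begin{equation}\label{family}
\sum_i\|tz_i\|_{[k_i]}^2\le168\Big(\sum_i\|z_i\|_{[k_i]}^2+\|\sigma\|^2\Big),\qquad \sigma=\Big(\sum_iz_i^2\Big)^{1/2},
\end{equation}
for every finite family of nonzero $z_i\in E$ and integers $k_i\ge1$. Here $\sigma$ is computed coordinatewise.

Normalize so that $\sum_i\|z_i\|_{[k_i]}^2+\|\sigma\|^2=1$. Replacing $z_i$ by $m$ copies of $z_i/\sqrt m$ changes neither side of \eqref{family}. So we may assume that
\[
p_i:=s_{k_i}\|z_i\|_{[k_i]}^2\le1.
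\]
Let $\xi_i$ be independent symmetric random variables with $|\xi_i|=p_i^{-1/2}$ with probability $p_i$, and $\xi_i=0$ otherwise. Put $\zeta=\sum\xi_iz_i\in E$.

\medskip\noindent\emph{Lower estimate for $t\zeta$.}
Fix $l$, and let $I=\{i:k_i\le l,\ \xi_i\ne0\}$. Then $\Ex\,\#I\le s_l$. For each $i$ with $k_i\le l$, Markov's inequality shows that the event $\{\#I\le3s_l\}$ has probability at least $1/2$ conditionally on $\xi_i\neq0$. On this event, sets attaining $\nu_{s_l}(tz_i)$ for $i\in I$ have a union of size at most $3s_l^2\le s_{l+1}$. Restrict $t\zeta$ to this union, and average first over the signs of the $\xi_i$. We obtain
\[
\Ex\,\nu_{s_{l+1}}(t\zeta)^2\ge\Ex\Big(1_{\{\#I\le3s_l\}}\sum_{k_i\le l}\xi_i^2\,\nu_{s_l}(tz_i)^2\Big)\ge\frac12\sum_{k_i\le l}\nu_{s_l}(tz_i)^2.
\]
Multiplying by $\theta^{l+1}$ and summing gives
\begin{equation}\label{low}
\Ex\|t\zeta\|^2\ge\frac14\sum_i\|tz_i\|_{[k_i]}^2.
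\end{equation}

\noindent\emph{Upper estimate for $\zeta$.}
Fix $l$ again. Let $D$ be the set of the $s_{l+1}$ largest coordinates of $\sigma$ (all coordinates if $s_{l+1}\ge N$). If $k_i\le l+1$, define $D_i$ in the same way from the moduli of the coordinates of $z_i$. Otherwise put $D_i=\emptyset$. Write $z_i=a_i+b_i$ with $a_i=1_{D\cup D_i}z_i$, and put $\alpha_l=\sum\xi_ia_i$ and $\beta_l=\sum\xi_ib_i$. Then
\[
\Ex|\alpha_l|^2=\sum_i|a_i|^2\le\nu_{s_{l+1}}(\sigma)^2+\sum_{k_i\le l+1}\nu_{s_{l+1}}(z_i)^2,
\]
so that $\sum_l\theta^l\,\Ex|\alpha_l|^2\le\theta^{-1}\le2$.

Next, by independence and symmetry,
\[
\Ex\|\beta_l\|_{\ell_4}^4\le3\|1_{D^c}\sigma\|_{\ell_4}^4+\sum_ip_i^{-1}\|b_i\|_{\ell_4}^4.
\]
Put $\gamma=4^{l+1}/s_{l+1}$. By Lemma \ref{tail}, the first term is at most $24\gamma\|\sigma\|^2$. If $k_i\le l+1$, the same lemma gives $p_i^{-1}\|b_i\|_{\ell_4}^4\le8\gamma\|z_i\|_{[k_i]}^2$. If $k=k_i>l+1$, it gives
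\[
\|b_i\|_{\ell_4}^4\le\nu_{s_k}(z_i)^4+8\cdot4^k\|z_i\|_{[k]}^4\le9\cdot4^k\|z_i\|_{[k]}^4,
\]
and hence $p_i^{-1}\|b_i\|_{\ell_4}^4\le9\cdot4^ks_k^{-1}\|z_i\|_{[k]}^2\le9\gamma\|z_i\|_{[k]}^2$. Altogether
\[
\Ex\|\beta_l\|_{\ell_4}^4\le24\gamma\le s_l^{-1}.
\]
Since $\nu_{s_l}(\beta_l)^2\le s_l^{1/2}\|\beta_l\|_{\ell_4}^2$, we get $\Ex\,\nu_{s_l}(\beta_l)^2\le1$. Therefore
\[
\Ex\|\zeta\|^2\le2\sum_l\theta^l\big(\Ex|\alpha_l|^2+1\big)\le42.
\]
Together with \eqref{low} and $\|t\|\le1$, this proves \eqref{family}.
\end{proof}

\section{Sparse contractions and Hilbert ultraproducts}

\subsection{A linear fractional map}
Let $H$ be a Hilbert space, and let $\Sigma(f,g)=(f,-g)$ on $H\oplus H$. Let $K$ be a contraction on $H$, and let $W$ be a self-adjoint operator on $H\oplus H$ with $0\le W\le\frac14I$. Put
\[
S=(I+\Sigma W)^{-1},\qquad \overline W=WS=W^{1/2}(I+W^{1/2}\Sigma W^{1/2})^{-1}W^{1/2}\ge0.
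\]
Define operators $F,G$ on $H$ by $S(Kg,g)=(Fg,Gg)$. Since $\|S-I\|\le1/3$, we have $\|G-I\|\le\sqrt2/3<1$. So we may define
\[
\mathcal M(W,K)=FG^{-1}.
\]
The Neumann series show that $\mathcal M(W,K)$ is a limit of noncommutative polynomials in $K$ and the four blocks of $W$, uniformly in $H$, $W$ and $K$. In particular, $\mathcal M(W_i,K)\to\mathcal M(W,K)$ strongly whenever $0\le W_i\le\frac14I$ and $W_i\to W$ strongly.

\begin{lemma}\label{mobius}
The operator $K'=\mathcal M(W,K)$ is a contraction. For all $g,g'\in H$, the vectors $h=(Kg,g)$ and $h'=(K'g',g')$ satisfy
\[
\ip{Wh'}{h'}+|K'g'-Kg|^2-|g'-g|^2\le\ip{\overline Wh}{h}.
\]
\end{lemma}

\begin{proof}
We have $(\Sigma+W)S=\Sigma$, and so $\Sigma S=\Sigma-\overline W$. Hence, for every $x\in H\oplus H$,
\begin{equation}\label{ident}
\ip{(\Sigma+W)Sx}{Sx}=\ip{\Sigma x}{x}-\ip{\overline Wx}{x}.
\end{equation}
The right side is nonpositive when $x$ has the form $(Kg,g)$. By construction, $S$ maps $\{(Kg,g):g\in H\}$ onto $\mathcal G=\{(K'g',g'):g'\in H\}$. So the quadratic form of $\Sigma+W$ is nonpositive on $\mathcal G$. As $W\ge0$, this implies $\|K'\|\le1$.

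Moreover $h'-Sh\in\mathcal G$. Expanding and using \eqref{ident}, we get
\begin{align*}
0&\ge\ip{(\Sigma+W)(h'-Sh)}{h'-Sh}\\
&=\ip{Wh'}{h'}+\ip{\Sigma(h'-h)}{h'-h}-\ip{\overline Wh}{h}.\qedhere
\end{align*}
\end{proof}

\subsection{Almost quadratic functions}
Let $\mathcal V$ be a subspace of $\R^N\oplus\R^N$. Let $B:\mathcal V\to[0,\infty)$ satisfy $B(\lambda u)=\lambda^2B(u)$ for $\lambda\in\R$. Define
\[
B^*(h)=\sup_{u\in\mathcal V}\big(2\ip uh-B(u)\big)\qquad(h\in\R^N\oplus\R^N).
\]
The function $B^*$ is convex, even, nonnegative and homogeneous of degree two. The operation $B\mapsto B^*$ reverses order, and $(cB)^*=c^{-1}B^*$ for $c>0$. Also $\ip uh^2\le B(u)B^*(h)$ whenever $B^*(h)<\infty$.

\begin{definition}
Let $n\ge2$. We say that $B$ is \emph{$n$-quadratic} if
\begin{enumerate}[(Q1)]
\item $|\Delta B(u,u')|\le\frac1n(B(u)+B(u'))$ for all $u,u'\in\mathcal V$;
\item $\nu_n(z)^2+\nu_n(y)^2\le\frac14B(u)$ for all $u=(z,y)\in\mathcal V$.
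\end{enumerate}
\end{definition}

If both components of $h$ are $n$-sparse, then (Q2) gives
\begin{equation}\label{bound}
|\ip uh|\le\tfrac12B(u)^{1/2}|h|,\qquad B^*(h)\le\tfrac14|h|^2.
\end{equation}

The next proposition is a version of Lemma \ref{mobius} that preserves sparsity. Its proof uses two standard facts.
\begin{enumerate}[(F1)]
\item Let $T_i$ and $T$ be bounded self-adjoint operators on a Hilbert space, with $T_ih\to Th$ for $h$ in a dense linear subspace. Then $\psi(T_i)\to\psi(T)$ strongly for every bounded continuous $\psi:\R\to\R$. No uniform bound on $\|T_i\|$ is needed. See \cite[Theorems VIII.25 and VIII.20]{RS}; the real case follows by complexification.
\item A bounded sequence of continuous functions on a compact space that tends to zero pointwise has convex combinations of arbitrarily small uniform norm. This follows from dominated convergence and Mazur's lemma.
\end{enumerate}

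\begin{proposition}\label{step}
For every $s\in\N$ and $\varepsilon>0$ there is an integer $n=n(s,\varepsilon)>s$ with the following property. Let $B$ be an $n$-quadratic function on a subspace $\mathcal V$ of some $\R^N\oplus\R^N$, and put
\[
\widehat B(z,y)=B(z,y)+\nu_s(z)^2-\nu_n(y)^2\ge0.
\]
Then for every $s$-sparse contraction $K$ on $\R^N$ there is an $n$-sparse contraction $K'$ on $\R^N$ such that, for all $s$-sparse $g,g'$,
\begin{equation}\label{stepineq}
B^*(K'g',g')+|K'g'-Kg|^2-|g'-g|^2\le\widehat B^*(Kg,g)+\varepsilon(|g|^2+|g'|^2).
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of all tuples $\tau=(n,N,\mathcal V,B,K,g,g')$ such that $n>s^2$, $B$ is $n$-quadratic on $\mathcal V\subseteq\R^N\oplus\R^N$, $K$ is an $s$-sparse contraction, and $g,g'$ are $s$-sparse with $|g|^2+|g'|^2\le1$.

\medskip\noindent\emph{Step 1: a sequence of candidates.}
Define a symmetric $2N\times2N$ matrix $V$ by
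\[
V_{jk}=\tfrac14\big(B^*(e_j+e_k)-B^*(e_j-e_k)\big).
\]
By \eqref{bound}, its entries have modulus at most $1$. For $i\in\N$, replace by zero the entries of modulus less than $1/i$. Call the result $V_i$ if it is $i^2$-sparse, and put $V_i=0$ otherwise. In either case $\|V_i\|\le i^2$.

Let $\psi(\lambda)=\min\{\max\{\lambda,0\},\frac14\}$. Approximate $\mathcal M$ by polynomials, and approximate $\psi$ by polynomials on $[-i^2,i^2]$. This gives a noncommutative polynomial $p_i$ such that
\[
\|p_i(T,C)-\mathcal M(\psi(T),C)\|\le\frac1{2i}
\]
for every contraction $C$ on a Hilbert space $H$ and every self-adjoint $T$ on $H\oplus H$ with $\|T\|\le i^2$. Here the variables of $p_i$ are $C$ and the four blocks of $T$. Put
\[
K_i'=\big(1+\tfrac1{2i}\big)^{-1}p_i(V_i,K).
\]
By Lemma \ref{mobius}, $K_i'$ is a contraction. It is $d_i$-sparse for some $d_i$ depending only on $i$ and $s$, and it does not depend on $g,g'$.

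If $n\ge sd_i$, let $\delta_i(\tau)$ be the positive part of
\[
B^*(K_i'g',g')+|K_i'g'-Kg|^2-|g'-g|^2-\widehat B^*(Kg,g).
\]
Otherwise put $\delta_i(\tau)=0$. By \eqref{bound}, $0\le\delta_i\le3$. We claim that
\begin{equation}\label{claim}
\lim_{i\to\infty}\lim_{\U}\delta_i(\tau)=0
\end{equation}
for every ultrafilter $\U$ on $\mathcal T$ along which $n\to\infty$. Fix such a $\U$ during Steps 2 and 3.

\medskip\noindent\emph{Step 2: passing to the ultraproduct.}
In the Hilbert ultraproduct of the spaces $\R^{N(\tau)}$, call \emph{atoms} the classes of families $(e_{k(\tau)})_\tau$. Two atoms are either equal or orthogonal. Let $\mathcal H$ be their closed linear span. Their algebraic span consists of the classes of \emph{sparse families}, that is, of bounded families whose supports have bounded size. We use the same words for $\mathcal H\oplus\mathcal H$.

A bounded family of $d$-sparse matrices, with $d$ fixed, induces an operator on $\mathcal H$ or on $\mathcal H\oplus\mathcal H$. This correspondence respects sums, products and adjoints. Denote by $\mathbf K$, $\mathbf K_i'$ and $T_i$ the operators induced by $K$, $K_i'$ and $V_i$. Then
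\begin{equation}\label{Ki}
\|\mathbf K_i'-\mathcal M(\psi(T_i),\mathbf K)\|\le1/i.
\end{equation}

By (Q1), the families $u=(u_\tau)$ with $u_\tau\in\mathcal V_\tau$ and $\sup_\tau B_\tau(u_\tau)<\infty$ form a vector space $\mathcal E$. On it, $b(u)=\lim_\U B_\tau(u_\tau)$ is nonnegative, is homogeneous of degree two, and satisfies the parallelogram law exactly. By the Jordan--von Neumann argument, $b$ is a positive semidefinite quadratic form. Let $\widetilde{\mathcal E}$ be the associated Hilbert space. By \eqref{bound}, there is an operator $L:\widetilde{\mathcal E}\to\mathcal H\oplus\mathcal H$ with $\|L\|\le\frac12$ and
\[
\ip{Lu}{h}=\lim_\U\ip{u_\tau}{h_\tau}
\]
for every $u\in\mathcal E$ and every sparse family $h$. Put $W=LL^*$, so that $0\le W\le\frac14I$.

Let $h$ be a sparse family. In the definition of $B_\tau^*(h_\tau)$, only those $u_\tau$ with $2\ip{u_\tau}{h_\tau}\ge B_\tau(u_\tau)$ matter. By \eqref{bound}, they satisfy $B_\tau(u_\tau)\le|h_\tau|^2$ once $n(\tau)$ is large. So almost maximizers form an element of $\mathcal E$, and
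\begin{equation}\label{limB}
\lim_\U B_\tau^*(h_\tau)=\sup_{u\in\mathcal E}\big(2\ip{Lu}{h}-b(u)\big)=\ip{Wh}{h}.
\end{equation}

Now let $u\in\mathcal E$, and write $u_\tau=(z_\tau,y_\tau)$ and $Lu=(\alpha,\beta)$. Each $\nu_s(z_\tau)$ is attained at an $s$-sparse unit vector, and these vectors form a sparse family. Hence $\lim_\U\nu_s(z_\tau)\le|\alpha|$. On the other hand, the members of any sparse family are $n(\tau)$-sparse for $\U$-almost all $\tau$. Hence $\lim_\U\nu_{n(\tau)}(y_\tau)\ge|\beta|$. It follows that
\[
\lim_\U\widehat B_\tau(u_\tau)\le b(u)+\ip{\Sigma Lu}{Lu}.
\]
Consequently, for every sparse family $h$,
\begin{equation}\label{limhat}
\begin{split}
\lim_\U\widehat B_\tau^*(h_\tau)&\ge\sup_{u\in\mathcal E}\big(2\ip{Lu}{h}-b(u)-\ip{\Sigma Lu}{Lu}\big)\\
&=\ip{L(I+L^*\Sigma L)^{-1}L^*h}{h}=\ip{\overline Wh}{h}.
\end{split}
\end{equation}
The last equality is seen by comparing Neumann series.

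\medskip\noindent\emph{Step 3: convergence of the candidates.}
Let $e=(e_{j(\tau)})$ and $e'=(e_{k(\tau)})$ be atoms of $\mathcal H\oplus\mathcal H$. Polarizing \eqref{limB} gives
\[
\lim_\U V_{j(\tau)k(\tau)}=\ip{We}{e'}.
\]
For fixed $i$, the truncation in Step 1 is $i^2$-sparse for $\U$-almost all $\tau$. Indeed, otherwise there would be an atom $e$ and $i^2+1$ distinct atoms $e'$ with $|\ip{We}{e'}|\ge1/i$, contrary to $\|W\|\le\frac14$.

Therefore $\ip{T_ie}{e'}$ is always either $0$ or $\ip{We}{e'}$, and it equals $\ip{We}{e'}$ when the latter has modulus greater than $1/i$. The atoms form an orthonormal basis, so $T_ie\to We$ for every atom $e$. By (F1), $\psi(T_i)\to\psi(W)=W$ strongly. By \eqref{Ki}, $\mathbf K_i'\to\mathcal M(W,\mathbf K)$ strongly.

For fixed $i$, the families $(K_i'g',g')$ and $(Kg,g)$ are sparse. Apply \eqref{limB} to the first and \eqref{limhat} to the second, and then let $i\to\infty$. Lemma \ref{mobius} now yields \eqref{claim}.

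\medskip\noindent\emph{Step 4: convex combinations.}
The ultrafilters along which $n\to\infty$ form a compact subset of the Stone--\v Cech compactification of $\mathcal T$. Each $\delta_i$ defines a continuous function on this set. By \eqref{claim} and (F2), some finite convex combination $\sum\lambda_i\delta_i$ is smaller than $\varepsilon$ on it. So there is $n_0$ such that $\sum\lambda_i\delta_i(\tau)<\varepsilon$ whenever $n(\tau)\ge n_0$. Otherwise, the tuples violating this inequality would carry an ultrafilter along which $n\to\infty$.

Choose $n$ larger than $n_0$, $s^2$ and $s\sum_{\lambda_i>0}d_i$, and put $K'=\sum\lambda_iK_i'$. This is an $n$-sparse contraction. The left side of \eqref{stepineq} is convex in $K'$. So \eqref{stepineq} holds when $|g|^2+|g'|^2=1$, and then in general by homogeneity.
\end{proof}

\section{Extension of operators}

\subsection{The finite dimensional case}
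Put $n(s)=n(s,4^{-s}/38)$. Fix a nondecreasing function $\Gamma:\N\to\N$ with
\[
\Gamma(s)\ge\max\big\{100\cdot4^ss^2,\ 2^{13n(s)+1}n(s)\big\}.
\]
Call $\mathbf s$ \emph{admissible} if $s_{l+1}\ge\Gamma(s_l)$ for all $l$. An admissible sequence satisfies $s_l\ge l$, and hence \eqref{growth}.

\begin{theorem}\label{finite}
Let $\mathbf s$ be admissible, and let $E$ be a subspace of $\R^N\subseteq X_{\mathbf s}$. Every operator $t:E\to\R^N$ has an extension $T:\R^N\to\R^N$ with $\|T\|\le2080\,\|t\|$.
\end{theorem}

\begin{proof}
We assume $\|t\|\le1/130$ and find $T$ with $\|T\|\le16$. Apply Proposition \ref{dom} to $130\,t$. We obtain a form $\phi\le\|\cdot\|^2$ such that
\begin{equation}\label{small}
\|tz\|_{[l]}^2\le\tfrac1{100}Q_l(z),\qquad\text{where } Q_l(z)=\phi(z)+\|z\|_{[l]}^2 .
\end{equation}
Put $n_l=n(s_l)$, so that $s_l<n_l<s_{l+1}$. Let $\Phi_l$ be the function of Lemma \ref{para} with $n=n_l$ and $r=13n_l$. Then
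\begin{equation}\label{sandwich}
\nu_{s_l}^2\le\nu_{n_l}^2\le\Phi_l\le\nu_{s_{l+1}}^2.
\end{equation}
Identify $E$ with $\mathcal V=\{(z,-tz):z\in E\}$. For $l\ge1$, define on it
\[
B_l(z)=\phi(z)+\sum_{m>l}\theta^m\big(\Phi_{m-1}(z)-\Phi_m(tz)\big).
\]

\medskip\noindent\emph{Step 1: the function $\theta^{-l}B_l$ is $n_l$-quadratic.}
Let $P_l(z)=\phi(z)+\sum_{m>l}\theta^m\Phi_{m-1}(z)$. By \eqref{sandwich} and \eqref{small},
\[
P_l(z)\ge\theta Q_l(z),\qquad\sum_{m>l}\theta^m\Phi_m(tz)\le2\|tz\|_{[l]}^2\le\tfrac1{50}Q_l(z).
\]
Hence $B_l\ge\frac12P_l\ge\frac13Q_l$. Since $\Delta\phi=0$, Lemma \ref{para} gives
\begin{align*}
|\Delta B_l(z,z')|&\le\frac4{13n_l}\big(\|z\|_{[l]}^2+2\|tz\|_{[l]}^2+\|z'\|_{[l]}^2+2\|tz'\|_{[l]}^2\big)\\
&\le\frac{4\cdot1.02\cdot3}{13n_l}\big(B_l(z)+B_l(z')\big).
\end{align*}
This proves (Q1). For (Q2), we have
\[
\theta^{-l}B_l(z)\ge\tfrac12\theta^{-l}P_l(z)\ge\tfrac{19}2\,\nu_{n_l}(z)^2
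\]
and
\[
\nu_{n_l}(tz)^2\le\theta^{-l-1}\|tz\|_{[l]}^2\le\tfrac3{95}\,\theta^{-l}B_l(z).
\]
It remains to note that $\frac2{19}+\frac3{95}<\frac14$.

\medskip\noindent\emph{Step 2: iteration.}
Put $K_0=0$. Suppose that $K_{l-1}$ is an $s_l$-sparse contraction. Apply Proposition \ref{step} with $s=s_l$, $\varepsilon=4^{-s_l}/38$, $B=\theta^{-l}B_l$ and $K=K_{l-1}$. Call the resulting contraction $K_l$. It is $n_l$-sparse, hence $s_{l+1}$-sparse, and the induction continues.

For $l\ge2$, \eqref{sandwich} gives
\[
\widehat B\ge\theta^{-l}B_l+\Phi_{l-1}(z)-\Phi_l(tz)=\theta^{-l}B_{l-1},
\]
and therefore $\widehat B^*\le\theta^lB_{l-1}^*$. For $l=1$ we shall only use $\widehat B^*(0)=0$.

Choose $M$ with $s_M\ge N$. Call $\mathbf g=(g_0,\dots,g_M)$ a \emph{chain} if $g_0=0$ and each $g_l\in\R^N$ is $s_l$-sparse. For a chain, put
\[
\mathcal D(\mathbf g)=\sum_{l=1}^M\theta^{-l}|g_l-g_{l-1}|^2,\qquad f_l=K_lg_l .
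\]
By the Cauchy--Schwarz inequality, $|g_l|^2\le19\,\mathcal D(\mathbf g)$. Multiply \eqref{stepineq} by $\theta^{-l}$, and use $\theta^{-l}4^{-s_l}\le2^{-l}$. We get
\[
B_l^*(f_l,g_l)+\theta^{-l}|f_l-f_{l-1}|^2\le B_{l-1}^*(f_{l-1},g_{l-1})+\theta^{-l}|g_l-g_{l-1}|^2+2^{-l}\mathcal D(\mathbf g),
\]
where the first term on the right is to be read as $0$ for $l=1$. Summing over $l$ gives
\begin{equation}\label{tele}
B_M^*(f_M,g_M)+\sum_{l=1}^M\theta^{-l}|f_l-f_{l-1}|^2\le2\,\mathcal D(\mathbf g).
\end{equation}

\medskip\noindent\emph{Step 3: the extension.}
We first observe that chains norm $\R^N$:
\begin{equation}\label{norming}
\|y\|\le\sqrt{20}\,\sup\{\ip y{g_M}:\mathcal D(\mathbf g)\le1\}.
\end{equation}
Indeed, choose increasing sets $A_l$ attaining $\nu_{s_l}(y)$, and let $g_l=\sum_{m\le l}\theta^m1_{A_m}y$. This is a chain, and
\[
\ip y{g_M}=\mathcal D(\mathbf g)=\sum_{l\le M}\theta^l\nu_{s_l}(y)^2\ge\tfrac1{20}\|y\|^2.
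\]

Let $R$ be the transpose of $K_M$, and let $\mathcal D(\mathbf g)\le1$. The vector $f_l-f_{l-1}$ is $2n_ls_l$-sparse, and $2n_ls_l\le s_{l+1}$. So for $x\in\R^N$, the Cauchy--Schwarz inequality and \eqref{tele} give
\[
\ip{Rx}{g_M}=\sum_{l=1}^M\ip x{f_l-f_{l-1}}\le\sum_{l=1}^M\nu_{s_{l+1}}(x)\,|f_l-f_{l-1}|\le\sqrt{2/\theta}\,\|x\|.
\]
By \eqref{norming}, $\|R\|\le7$ on $\R^N\subseteq X_{\mathbf s}$.

For $z\in E$, \eqref{tele} also gives
\[
\ip{Rz-tz}{g_M}^2=\ip{(z,-tz)}{(f_M,g_M)}^2\le2B_M(z).
\]
Consider the positive definite quadratic form $q(x)=\phi(x)+\sum_{m>M}\theta^m|x|^2$ on $\R^N$. We have $B_M\le q$ on $E$. Since $s_M\ge N$, we also have $q\le2\|\cdot\|^2$ on $\R^N$. By \eqref{norming},
\[
\|(t-R)z\|^2\le40\,q(z)\qquad(z\in E).
\]
Let $P$ be the $q$-orthogonal projection of $\R^N$ onto $E$. Then $T=R+(t-R)P$ extends $t$, and $\|T\|\le7+\sqrt{80}<16$.
\end{proof}

\subsection{Proofs of the main theorems}

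\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathbf s$ be admissible and $X=X_{\mathbf s}$. By Lemma \ref{cotype}, $X$ is not isomorphic to $\ell_2$.

Let $t:E\to X$ be an operator on a subspace of $X$. Choose increasing finite dimensional subspaces $E_m\subseteq E$, $m\ge2$, with dense union. Choose $N_m\to\infty$ so that the coordinate projection $\pi_m$ onto $\R^{N_m}$ satisfies
\[
\|\pi_mx\|\ge(1-1/m)\|x\|\qquad(x\in E_m).
\]
The map $\pi_mx\mapsto\pi_mtx$ is well defined on $\pi_mE_m$, and its norm is at most $(1-1/m)^{-1}\|t\|$. Extend it to an operator $T_m$ on $\R^{N_m}$ by Theorem \ref{finite}. Since $X$ is reflexive, the operators $T_m\pi_m$ have a cluster point $T$ in the weak operator topology, and $\|T\|\le2080\|t\|$. For $x\in\bigcup E_m$, we eventually have $T_m\pi_mx=\pi_mtx$, which tends to $tx$. So $T$ extends $t$.

For real $a\ge1$, the sequence $\mathbf s^a=(s_{\lfloor al\rfloor})_{l\geq1}$ is again admissible. By Lemma \ref{cotype} and the monotonicity of $c_m$ in $m$, the ratio $c_{s_j}(X_{\mathbf s^a})/\theta^{-j/a}$ stays bounded above and away from zero as $j\to\infty$. An isomorphism changes all the constants $c_m$ by a bounded factor. Hence the spaces $X_{\mathbf s^a}$, $a\ge1$, are mutually non-isomorphic.
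\end{proof}

An infinite dimensional reflexive space is not an $\mathcal L_\infty$-space. So $X$ is a counterexample to both Questions \ref{q1} and \ref{q2}.

The next proof adapts the argument of \cite{LR}. Note that $X\simeq X\oplus X$, because the basis is symmetric.

\begin{proof}[Proof of Theorem \ref{auto}]
Let $Y\simeq X$ be a subspace on which the quotient map $X\to X/E$ is an isomorphism. Then $E\oplus Y$ is closed. Since $Y\simeq X$, the projection of $E\oplus Y$ onto $Y$ along $E$ extends to a projection $Q$ of $X$ onto $Y$. Write $Y=Y_1\oplus Y_2$ with $Y_1\simeq Y_2\simeq X$. Then
\[
X=(\ker Q\oplus Y_1)\oplus Y_2,\qquad E\subseteq\ker Q,\qquad\ker Q\oplus Y_1\simeq X.
\]
So some isomorphism of $X$ onto $X\oplus X$ carries $E$ into $X\oplus\{0\}$. The same holds for $F$.

It is therefore enough to extend $(x,0)\mapsto(tx,0)$ to an automorphism of $X\oplus X$, for arbitrary isomorphic subspaces $E,F$ of $X$. Let $T$ and $S$ be extensions to $X$ of $t$ and $t^{-1}$. The automorphism
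\[
\begin{pmatrix}I&0\\-S&I\end{pmatrix}\begin{pmatrix}I&T-I\\0&I\end{pmatrix}\begin{pmatrix}I&0\\I&I\end{pmatrix}
\]
sends $(x,0)$ to $(Tx,x-STx)$. For $x\in E$, this is $(tx,0)$.
\end{proof}

\subsection{Further consequences}

\begin{corollary}\label{cons}
Let $X$ be as in Theorem \ref{main}.
\begin{enumerate}[(a)]
\item The complexification of $X$ is extensible as a complex space.
\item A subspace of $X$ that is isomorphic to a complemented subspace of $X$ is itself complemented. This applies in particular to every copy of $X$.
\item Every operator from $X^*$ into a quotient of $X^*$ lifts to an operator on $X^*$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) As a real space, the complexification is isomorphic to $X$. If $T$ is a real-linear extension of a complex-linear operator, then $\frac12(T-iTi)$ is a complex-linear extension.

(b) Let $t$ be an isomorphism of $E$ onto the range of a projection $Q$, and let $T$ extend $t$. Then $t^{-1}QT$ is a projection onto $E$.

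(c) The adjoint of an operator $X^*\to X^*/F$ maps the subspace $F^\perp$ of $X$ into $X$. Extend it, and take adjoints again.
\end{proof}

\section{Questions and comments}

\begin{remark}\label{notauto}
The space $X$ contains a complemented copy of $\ell_2$, so $X\simeq X\oplus\ell_2\simeq X\oplus X$. Thus $X$ contains two copies of itself whose quotients are isomorphic to $\ell_2$ and to $X$, respectively. No automorphism maps one onto the other. So $X$ is not automorphic, and the hypothesis of Theorem \ref{auto} cannot be weakened to infinite codimension.
\end{remark}

The original problem of \cite{LR} therefore remains open.

\begin{question}
Is there an infinite dimensional separable automorphic space that is isomorphic neither to $c_0$ nor to $\ell_2$?
\end{question}

The function $\Gamma$ comes from a compactness argument, and our proof gives no estimate for it.

\begin{question}
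For which weights $\omega$ is $d(\omega,2)$ extensible? Is it extensible for $\omega_j=1/\log(j+1)$?
\end{question}

Finally, our examples all lie on the near-Hilbert side of the dichotomy of \cite{CP}.

\begin{question}
Is every infinite dimensional separable extensible $\mathcal L_\infty$-space isomorphic to $c_0$?
\end{question}

\end{document}
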